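\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\hypersetup{linktocpage}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
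\newtheorem{rem}{Remark}

\begin{document}

\title[Higher order fixed points on Fano manifolds]{Higher order fixed points on Fano manifolds and the conjectures of Hwang and Mok}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vector fields on Fano manifolds that vanish to high order at a general point. Hwang and Mok conjectured that, in Picard number one, this order is at most two and the automorphism group of an $n$--dimensional manifold has dimension at most $n^2+2n$. We show that both conjectures are false. On a series of two--orbit varieties found by Pasquier, the order grows at least like $\sqrt{n/2}$ and the dimension like $2^{\sqrt{2n}}$. On the other hand, we prove both statements for every Fano manifold whose minimal rational tangents span the tangent space. The variety of these tangents may be singular or reducible.
\end{abstract}

\maketitle
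\tableofcontents

\section{Introduction}

We use freely the basic theory of rational curves on Fano manifolds, see \cite{Ko,Hw01}. Throughout the article, $X$ is a connected complex Fano manifold of dimension $n$. Its Picard number is arbitrary unless we say otherwise. The identity component $G$ of its automorphism group is a linear algebraic group, and we identify the Lie algebra $\fg$ of $G$ with the holomorphic vector fields on $X$. A property holds at a \emph{general} point if it holds on a dense Zariski open subset.

Let us fix the notation for a point $x\in X$.
\begin{itemize}
\item We write $\fg^k_x$ for the space of fields in $\fg$ that vanish to order at least $k$ at $x$. Thus $\fg^1_x$ is the isotropy algebra, and the flows of the elements of $\fg^2_x$ have a \emph{higher order fixed point} at $x$.
\item The \emph{linear part} of $u\in\fg^1_x$ is the endomorphism $a\mapsto\partial_au(x)$ of $T_xX$. The \emph{Hessian} of $w\in\fg^2_x$ is the symmetric map $A(a,a')=\partial_a\partial_{a'}w(x)$ with values in $T_xX$. Neither depends on the coordinates.
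\item We write $\fr$ for the Lie algebra of the unipotent radical of $G$.
\end{itemize}

\begin{example}
If $X=\PP^n$, then $\fg^2_x$ consists of the fields $\lambda(z)\sum z_i\partial_{z_i}$ with $\lambda$ linear, and $\fg^3_x=0$. The dimension of $G$ is $n+n^2+n$.

The Fano manifold $\PP(\cO\oplus\cO(n-1))$ over $\PP^{n-1}$ has Picard number two. The translations of its fibers by sections of $\cO(n-1)$ give a field that vanishes to order $n-1$ at a general point.
\end{example}

Hwang and Mok \cite{HM} conjectured that the second behavior cannot occur in Picard number one. Precisely, they conjectured that every Fano manifold of Picard number one has the following two properties.
\begin{enumerate}
\item[(A)] At a general point $x$, we have $\fg^3_x=0$.
\item[(B)] We have $\dim G\le n^2+2n$, with equality only for $X\cong\PP^n$.
\end{enumerate}

The general result in this direction is due to Hwang \cite{Hw99}.

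\begin{prop}\label{hwang}
If $X$ has Picard number one, then $\fg^{n+1}_x=0$ at a general point.
\end{prop}

The sharper known results assume more about the rational curves on $X$.

\begin{defn}
A \emph{minimal family} is an irreducible component of the normalized space of rational curves on $X$ whose members through a general point form a non--empty projective variety. Let $\cK$ be a minimal family, or a finite union of minimal families. The \emph{variety of minimal rational tangents} $\cC_x\subset\PP(T_xX)$ at a general point $x$ consists of the tangent directions at $x$ of the members of $\cK$. We write $\hat\cC_x\subset T_xX$ for its affine cone.
\end{defn}

Every Fano manifold has a minimal family. Hwang and Mok proved the following case of their conjectures in \cite{HM}.

\begin{prop}\label{hm}
Suppose $X$ has Picard number one and a minimal family for which, at a general point, $\cC_x$ is irreducible and smooth and $\hat\cC_x$ spans $T_xX$. Then {\rm (A)} and {\rm (B)} hold.
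\end{prop}

Under the same three hypotheses, Fu, Ou and Xie \cite{FOX} classified the manifolds with $\dim G>n(n+1)/2$. We will determine which of the three hypotheses are needed for (A) and (B). The following varieties come from the classification of Pasquier \cite{Pa}, where they are labeled $(B_m,\omega_{m-1},\omega_m)$.

\begin{example}\label{exXm}
Let $m\ge3$, let $V=\C^{2m+1}$ carry a non--degenerate quadratic form, and let $S$ be the spin module, of dimension $2^m$. For an isotropic subspace $y\subset V$, let $S_y\subset S$ be its annihilator under Clifford multiplication. Let $Y$ and $Z$ be the varieties of isotropic subspaces of dimension $m-1$ and $m$, respectively. We put
$$X_m:=\{[a+s]:\ a\in\textstyle\bigwedge^{m-1}y,\ s\in S_z\text{ for some }y\in Y,\ z\in Z,\ y\subset z\}.$$
This is a subvariety of $\PP(\bigwedge^{m-1}V\oplus S)$.
\end{example}

We can now state the two main results. The first one disproves both conjectures.

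\begin{thm}\label{main1}
The variety $X_m$ is a Fano manifold of Picard number one and dimension $n=m(m+3)/2$, with the following properties.
\begin{enumerate}
\item At a general point, some non--zero vector field vanishes to order at least $\lfloor m/2\rfloor$. Thus {\rm (A)} fails for $m\ge6$.
\item We have $\dim G\ge2^m+m(2m+1)+1$. Thus {\rm (B)} fails for $m\ge14$, and no polynomial in $n$ bounds $\dim G$ in Picard number one.
\item The lines on $X_m$ through a general point belong to one minimal family. Its variety $\cC_x$ is irreducible and smooth, and $\hat\cC_x$ spans a subspace of dimension $3m-1<n$.
\end{enumerate}
\end{thm}
\begin{proof}
The first sentence is Lemma \ref{smooth}. Claims (1) and (2) follow from Proposition \ref{spinor} and Corollary \ref{numbers}. Claim (3) is Proposition \ref{vmrt}.
\end{proof}

\begin{thm}\label{main2}
Let $X$ be a Fano manifold of any Picard number, and let $\cK$ be a finite union of minimal families. Suppose $\hat\cC_x$ spans $T_xX$ at a general point. Then, at a general point,
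\begin{enumerate}
\item $\fr\cap\fg^2_x=0$,
\item the map $\fg^2_x\to T^*_xX$ that sends a field with Hessian $A$ to the form $a\mapsto\tr A(a,\cdot)$ is injective.
\end{enumerate}
Moreover, {\rm (A)} and {\rm (B)} hold.
\end{thm}
\begin{proof}
Claim (1) is Theorem \ref{key}. The rest follows from it by Corollary \ref{bounds}.
\end{proof}

\begin{cor}
The hypotheses of irreducibility, smoothness and Picard number one can all be removed from Proposition \ref{hm}. The hypothesis that $\hat\cC_x$ spans $T_xX$ cannot be removed, even if the others are kept.
\end{cor}

\begin{rem}
The varieties $X_m$ and their automorphism groups are due to Pasquier \cite[Theorems 0.1 and 1.11]{Pa}. In particular, equality holds in Theorem \ref{main1}(2), and the failure of (B) is a numerical consequence of his computation. We do not know of a place where this consequence, or the failure of (A), has been recorded. Kanemitsu \cite{Ka} used the same varieties to disprove the conjectured stability of the tangent bundle in Picard number one. We give direct proofs of everything that we need about $X_m$.
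\end{rem}

Our approach to Theorem \ref{main2} comes from the work of Gregorovi\v c and Zalabov\'a \cite{GZ} on homogeneous parabolic geometries. They regard the isotropy as an algebraic group and take its Levi decomposition. They then use the eigenvalues of certain semisimple isotropy elements, the generalized symmetries, to control the automorphisms with a higher order fixed point, and they pass to leaf spaces of invariant distributions. There is no Cartan connection in our setting. The weight of a semisimple isotropy element on the anticanonical bundle takes the place of their curvature condition, and it forces the fields that could violate (A) or (B) into $\fr$. We then exclude these fields by rescaling their flows transversally to the leaves of an invariant foliation.

The study of a vector field along a minimal curve in Lemma \ref{along} follows \cite{Hw99,HM}. The idea of obtaining a contradiction at a smooth point of $\cC_x$ through which two lines pass also comes from \cite{HM}. The new step is to show that the two lines meet already in the space of curves through $x$. This space is smooth even when $\cC_x$ is not.

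\medskip
{\bf Outline of the article:}
The second section recalls the facts on minimal families that we use, and describes a field with a higher order fixed point along their members.

The third section shows that such a field lies in $\fr$ if its Hessian is trace--free, see Proposition \ref{radical}.

The fourth section brings a suitable element of $\fr\cap\fg^2_x$ to a normal form and finds the limit of its rescaled flow, see Proposition \ref{normal}.

The fifth section compares this limit with the minimal curves and proves Theorem \ref{key}.

The sixth section constructs the vector fields on $X_m$, see Proposition \ref{spinor}.

Appendix \ref{ApA} computes the minimal rational tangents of $X_m$, and Appendix \ref{ApB} contains a table of values.

\section{Minimal rational curves and higher order fixed points}

Let us fix a finite union $\cK$ of minimal families. Let $\cU\to\cK$ be the universal $\PP^1$--bundle, and let $\cU_x$ be the fiber over $x$ of the evaluation map $\cU\to X$. The connected group $G$ acts on $\cU$. We need the following known facts. For (1) see \cite[II.2, II.3]{Ko}, for (2) see \cite[Theorems 3.3 and 3.4]{Ke}, and for (3) see \cite[Section 1]{Hw01}.

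\begin{prop}\label{facts}
There is a dense $G$--invariant Zariski open set $X^\circ\subset X$ with the following properties.
\begin{enumerate}
\item The evaluation map is smooth and projective over $X^\circ$. For $x\in X^\circ$, the points of $\cU_x$ are the classes $[f]$ of maps $f:\PP^1\to X$ that are birational onto a member of $\cK$ and satisfy $f(0)=x$, modulo the automorphisms of $\PP^1$ fixing $0$. Locally on $\cU$, the representatives $f$ can be chosen holomorphically.
\item Each such $f$ is an immersion at $0$. The tangent map $\tau([f]):=[f'(0)]$ is a finite $G$--equivariant morphism from $\cU|_{X^\circ}$ to $\PP(TX^\circ)$, and $\tau(\cU_x)=\cC_x$.
\item A dense subset of $\cU_x$ consists of \emph{standard} curves, that is, of curves with
$$f^*TX=\cO(2)\oplus\cO(1)^p\oplus\cO^q.$$
Let $f$ be standard, $\alpha=f'(0)$ and $P=\cO(2)\oplus\cO(1)^p$. Then $\cO(2)$ is the image of $T\PP^1$, and the differential of $\tau|_{\cU_x}$ at $[f]$ has image $\Hom(\C\alpha,P_0/\C\alpha)$.
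\end{enumerate}
\end{prop}

We write $[u,w]=\partial_uw-\partial_wu$ for the bracket of vector fields. If $w\in\fg^2_x$ has Hessian $A$, then the following rules hold.
\begin{itemize}
\item For every $u\in\fg$, the field $[u,w]$ lies in $\fg^1_x$ and has linear part $A(u(x),\cdot)$.
\item If $u\in\fg^1_x$ has linear part $\xi$, then $[u,w]$ lies in $\fg^2_x$ and has Hessian
\begin{equation}\label{der}
(a,a')\mapsto A(\xi a,a')+A(a,\xi a')-\xi A(a,a').
\end{equation}
\end{itemize}

\begin{lem}\label{along}
Let $x\in X^\circ$, and let $w\in\fg^2_x$ have Hessian $A$.
\begin{enumerate}
\item We have $A(\alpha,\alpha)\in\C\alpha$ for all $\alpha\in\hat\cC_x$.
\item Suppose $A(\alpha,\alpha)=0$ for all $\alpha\in\hat\cC_x$. Then $w$ vanishes along every member of $\cK$ through $x$. If $[f]\in\cU_x$ is standard, then the linear part of $w$ at each point of $f(\PP^1)$ has square zero.
\end{enumerate}
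\end{lem}
\begin{proof}
The flow of $w$ acts trivially on $T_xX$. Since $\tau$ is finite and equivariant, it acts trivially on $\cU_x$. Hence for each $[f]\in\cU_x$ there is a vector field $\omega$ on $\PP^1$ with $w\circ f=df(\omega)$. As $f$ is an immersion at $0$, the field $\omega$ has a double zero there. So $\omega=\frac\lambda2t^2\partial_t$ for some $\lambda\in\C$, and $A(\alpha,\alpha)=\lambda\alpha$ for $\alpha=f'(0)$. This proves (1). It also shows that $w\circ f=0$ under the assumption of (2).

Let $f$ now be standard. The linear parts of $w$ along $f$ form an endomorphism $\eta$ of $f^*TX$. It vanishes at $0$, and its derivative there is $A(\alpha,\cdot)$. A map $\cO(i)\to\cO(j)$ that has a zero vanishes identically unless $j>i$. Therefore $\eta(f^*TX)\subset P$, and $\eta|_P$ is given by a map $\cO(1)^p\to\cO(2)$.

We differentiate the identity $A(\alpha,\alpha)=0$ along $\cU_x$ and use Proposition \ref{facts}(3). This gives $A(\alpha,P_0)=0$. Thus $\eta|_P$ has a double zero at $0$. Its components are sections of $\cO(1)$, so $\eta|_P=0$ and $\eta^2=0$.
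\end{proof}

\section{Semisimple isotropy and the unipotent radical}

This section makes no assumption on minimal families, and the point $x$ is arbitrary. We use the Jordan and Levi decompositions in linear algebraic groups, see \cite{OV}.
\begin{itemize}
\item We write $\ft_x$ for the space of fields in $\fg^2_x$ whose Hessian satisfies $\tr A(a,\cdot)=0$ for all $a\in T_xX$.
\end{itemize}
The space $\ft_x$ is invariant under the stabilizer of $x$, and it contains $\fg^3_x$.

\begin{prop}\label{radical}
We have $\ft_x\subset\fr$.
\end{prop}
\begin{proof}
A torus that fixes $x$ and acts trivially on $T_xX$ acts trivially on $X$. So a semisimple element of $\fg^1_x$ with zero linear part is zero, and every element of $\fg^2_x$ is nilpotent.

Suppose that $w\in\ft_x$ has a non--zero image $\bar w$ in the reductive algebra $\fg/\fr$. By the Jacobson--Morozov theorem, there is an $\mathfrak{sl}_2$--triple $(\bar w,\bar h,\bar u)$ in $\fg/\fr$. Let $u\in\fg$ lift $\bar u$. Then $[w,u]$ lifts $\bar h$ and lies in $\fg^1_x$, and its linear part $-A(u(x),\cdot)$ is trace--free.

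The stabilizer of $x$ is algebraic, so the semisimple part $h$ of $[w,u]$ also lies in $\fg^1_x$. It lifts $\bar h$ and has a trace--free linear part. Since $\ad h$ preserves $\ft_x$, we may replace $w$ by its component of eigenvalue $2$. This does not change $\bar w$.

We next complete $w$ and $h$ to a triple in $\fg$, by an argument of Kostant \cite{Kos}. The semisimple element $h$ lies in a maximal reductive subalgebra $\fl$ with $\fg=\fl\oplus\fr$. Let $(w_0,h,u_0)$ be the triple in $\fl$ that lifts $(\bar w,\bar h,\bar u)$, and let $\fr_i$ be the eigenspaces of $\ad h$ in $\fr$. Then $w\in w_0+\fr_2$.

The unipotent group $\exp\fr_0$ centralizes $h$ and acts on the affine space $w_0+\fr_2$. The orbit of $w_0$ is open, because $[\fr_0,w_0]=\fr_2$ by the representation theory of $\mathfrak{sl}_2$. It is also closed, like every orbit of a unipotent group in an affine variety. Hence $w$ is conjugate to $w_0$ under $\exp\fr_0$, and $w,h$ belong to an $\mathfrak{sl}_2$--triple in $\fg$.

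We obtain an action of $SL_2(\C)$ on $X$ in which the Borel subgroup $B$ generated by $h$ and $w$ fixes $x$. If the whole group fixed $x$, it would act trivially on $T_xX$, because $w$ does and $\mathfrak{sl}_2$ is simple. This would force $h=0$.

So the orbit map $SL_2(\C)/B=\PP^1\to X$ is not constant. The pull--back of $-K_X$ is a homogeneous line bundle on $\PP^1$. Up to sign, its degree is the weight of $h$ on $\bigwedge^nT_xX$, which is zero. This contradicts the ampleness of $-K_X$.
\end{proof}

\begin{cor}\label{bounds}
Suppose $\fr\cap\fg^2_x=0$ at a general point. Then $\ft_x=0$ at a general point, and {\rm (A)} and {\rm (B)} hold.
\end{cor}
\begin{proof}
Proposition \ref{radical} gives $\ft_x=0$. Hence $\fg^3_x=0$ and $\dim\fg^2_x\le n$, so
$$\dim\fg=\dim\fg/\fg^1_x+\dim\fg^1_x/\fg^2_x+\dim\fg^2_x\le n+n^2+n.$$
In the case of equality, the linear parts of $\fg^1_x$ fill $\mathfrak{gl}(T_xX)$. They preserve $\cC_x$ for any minimal family, so $\cC_x=\PP(T_xX)$. Then the members through $x$ form a family of dimension $n-1$. By the theorem of Cho, Miyaoka and Shepherd-Barron \cite{CMS}, such a minimal family exists only on $\PP^n$.
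\end{proof}

In particular, (A) and (B) hold whenever $G$ is reductive.

\section{The normal form and the rescaled flow}

It remains to study $\fr\cap\fg^2_x$. We first choose a convenient element of this space. For a Hessian $A$, we put $\ker A:=\{a:A(a,\cdot)=0\}$.

\begin{prop}\label{normal}
Suppose $\fr\cap\fg^2_y\ne0$ at a general point $y$. Then every dense Zariski open subset of $X$ contains a point $x$ with a field $w\in\fr\cap\fg^2_x$ and holomorphic coordinates $(b,c)\in\C^r\times\C^{n-r}$ centered at $x$, such that the following holds.
\begin{enumerate}
\item The Hessian $A$ of $w$ is non--zero and takes its values in $\ker A$.
\item The space $\ker A$ is the tangent space of $\{b=0\}$ at $x$.
\item We have $w=w^b(b)\,\partial_b+w^c(b,c)\,\partial_c$, where $w^b=O(|b|^3)$ and $w^c=O(|b|^2)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\fj\subset\fr$ be a subalgebra of least dimension such that $\fj\cap\fg^2_y\neq0$ at a general point. Since $\fj$ is nilpotent, there is a non--zero linear form $\varphi$ on $\fj$ that vanishes on $[\fj,\fj]$. Its kernel is a smaller subalgebra. Hence, on a dense Zariski open set of points $y$,
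\begin{equation}\label{min}
\ker\varphi\cap\fg^2_y=0 .
\end{equation}
For these $y$, there is a unique $w_y\in\fj\cap\fg^2_y$ with $\varphi(w_y)=1$. The map $\pi:y\mapsto w_y$ is holomorphic. It is equivariant under $\exp\fj$, because $\varphi$ is invariant under the adjoint action.

Choose $x$ in the given open set so that $\pi$ has constant rank near $x$. Put $w:=w_x$, and let $A$ be its Hessian. For $a\in T_xX$, put $u_a:=d\pi_x(a)\in\ker\varphi$. The value and the first derivatives of $w_y$ vanish at $y$. Differentiating these identities in $y$, we see that $u_a\in\fg^1_x$ and that the linear part of $u_a$ is $-A(a,\cdot)$. Together with \eqref{min}, this gives
$$\ker d\pi_x=\ker A.$$
If $A=0$, then $\pi$ is constant near $x$, so $w$ vanishes on an open set. This contradicts $\varphi(w)=1$. Hence $A\ne0$.

The bracket $[u_a,w]$ lies in $\ker\varphi\cap\fg^2_x$, so it is zero. By \eqref{der}, the map $A(a,\cdot)$ is therefore a derivation of $A$. For three vectors $a_1,a_2,a_3$, put
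$$v_1=A(a_1,A(a_2,a_3)),\quad v_2=A(a_2,A(a_3,a_1)),\quad v_3=A(a_3,A(a_1,a_2)).$$
The derivation property says that each $v_i$ is the sum of the other two. So all three vanish, which proves (1).

Choose the coordinates so that the fibers of $\pi$ are given by $b=\mathrm{const}$. Then (2) holds. The flow of $w$ permutes these fibers, so the component $w^b$ depends only on $b$.

At every point $y$ of $\{b=0\}$ we have $w=w_y\in\fg^2_y$. Thus both components of $w$ are $O(|b|^2)$. Finally, the quadratic term of $w^b$ is the $b$--component of $\frac12A$, and this is zero by (1) and (2).
\end{proof}

The fibers of $\pi$ are the leaves of an $\exp\fj$--invariant foliation, and $w$ vanishes to second order along the leaf through $x$. The orbits of $w$ near this leaf have a limit that depends only on the direction from which they approach $x$. We use the coordinates $(b,c)$ to identify a neighborhood of $x$ with an open subset of $T_xX$.

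\begin{lem}\label{flow}
In the setting of Proposition \ref{normal}, let $Q\subset T_xX$ be compact. There are $\theta_0>0$ and holomorphic curves $\Gamma_a(\theta)$, $|\theta|<\theta_0$, depending continuously on $a\in Q$, with
$$\Gamma_a(0)=x,\qquad \Gamma_a'(0)=\tfrac12A(a,a),$$
and with the following property. If $z_\ep(a)=\ep a+O(\ep^2)$ uniformly on $Q$, then
$$\lim_{\ep\to0}\exp(\theta\ep^{-2}w)\,z_\ep(a)=\Gamma_a(\theta)$$
uniformly on $Q$. The germ of $\Gamma_a$ at $\theta=0$ depends only on $a$.
\end{lem}
\begin{proof}
Substitute $b=\ep B$. In the coordinates $(B,c)$, the field $\ep^{-2}w$ becomes
$$\Psi_\ep=\ep^{-3}w^b(\ep B)\,\partial_B+\ep^{-2}w^c(\ep B,c)\,\partial_c .$$
By Proposition \ref{normal}(3), this is holomorphic in $(\ep,B,c)$, including $\ep=0$, for $B$ bounded and $c,\ep$ small. The points $z_\ep(a)$ converge in these coordinates to $(a^b,0)$, where $a^b$ is the $b$--component of $a$.

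Let $(B(\theta),c(\theta))$ be the integral curve of $\Psi_0$ that starts at $(a^b,0)$. In the original coordinates, put $\Gamma_a(\theta):=(0,c(\theta))$. The convergence follows from the continuous dependence of integral curves on parameters and initial values. The $c$--component of $\Psi_0$ at $(a^b,0)$ is $\frac12A(a,a)$, by Proposition \ref{normal}(1) and (2).
\end{proof}

\section{Fano manifolds whose minimal rational tangents span}

Let us now combine the two descriptions of $w$. By a \emph{line} in $\cU_y$ we mean an irreducible curve of degree one with respect to $\tau^*\cO(1)$. The map $\tau$ is finite, so it maps such a curve isomorphically onto a line in $\PP(T_yX)$.

\begin{thm}\label{key}
If $\hat\cC_x$ spans $T_xX$ at a general point, then $\fr\cap\fg^2_x=0$ at a general point.
\end{thm}
\begin{proof}
The dimension of $\fr\cap\fg^2_x$ is constant on a dense Zariski open set. Suppose it is positive. Take $x$, $w$ and $A$ as in Proposition \ref{normal}, with $x\in X^\circ$ and with $\hat\cC_x$ spanning $T_xX$.

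For $\alpha\in\hat\cC_x$, Lemma \ref{along}(1) gives $A(\alpha,\alpha)=\lambda\alpha$. Then $\lambda^2\alpha=A(\alpha,A(\alpha,\alpha))=0$. Hence
\begin{equation}\label{null}
A(\alpha,\alpha)=0\quad\text{for all }\alpha\in\hat\cC_x,
\end{equation}
and Lemma \ref{along}(2) applies.

The tangent vectors of standard curves are dense in $\hat\cC_x$, and $A\neq0$. So there are standard curves $[f_\alpha],[f_\beta]\in\cU_x$ with $f_\alpha'(0)=\alpha$, $f_\beta'(0)=\beta$ and
$$e:=A(\alpha,\beta)\ne0.$$
We have $e\in\ker A$, whereas $\alpha,\beta\notin\ker A$. In particular, $e$ is proportional to neither $\alpha$ nor $\beta$. Let $\Gamma:=\Gamma_{\alpha+\beta}$ be the curve from Lemma \ref{flow}. By \eqref{null}, it satisfies $\Gamma'(0)=e$. We divide the rest of the proof into three steps.

\smallskip
(a) \emph{We construct a line $\Lambda\subset\cU_x$ through $[f_\beta]$ that lies over $\PP\langle\beta,e\rangle$.}

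Put $y_\ep:=f_\alpha(\ep)$. By Lemma \ref{along}(2), the field $w$ vanishes at $y_\ep$, and its linear part $\eta_\ep$ there satisfies $\eta_\ep^2=0$. In our coordinates, $\eta_\ep=\ep A(\alpha,\cdot)+O(\ep^2)$.

By Proposition \ref{facts}(1), there is a holomorphic family of maps $f_\ep$ with $[f_\ep]\in\cU_{y_\ep}$ and $f_0=f_\beta$. Put $\beta_\ep:=f_\ep'(0)$. Then
\begin{equation}\label{line}
\tau\big([\exp(tw)\circ f_\ep]\big)=[\beta_\ep+t\,\eta_\ep\beta_\ep],\qquad \eta_\ep\beta_\ep=\ep\,(e+O(\ep)).
\end{equation}
The flow of $w\in\fr$ is an algebraic action of the additive group. So for small $\ep\ne0$, the closure of the orbit of $[f_\ep]$ is a line $\Lambda_\ep\subset\cU_{y_\ep}$.

The evaluation map is projective over $X^\circ$, and $\tau^*\cO(1)$ is relatively ample. Hence, along some sequence $\ep\to0$, the curves $\Lambda_\ep$ converge to an effective cycle $\Lambda$ in $\cU_x$. From now on, $\ep$ runs through this sequence. The cycle $\Lambda$ has degree one, so it is a line. It contains $[f_\beta]$, and by \eqref{line} its image under $\tau$ is $\PP\langle\beta,e\rangle$. Let $[g]\in\Lambda$ be the point over $[e]$.

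\smallskip
(b) \emph{We show that the germ of $\Gamma$ is the branch of $g$ at $0$.}

Choose a closed disc $\Delta$ around $0\in\PP^1$ on which $g$ is an embedding. Choose an open neighborhood $\Omega$ of $x$ whose closure does not meet $g(\partial\Delta)$. Fix $\theta\ne0$ so small that $\Gamma_{\alpha+\sigma\beta}(\theta)\in\Omega$ for all $\sigma\in[0,1]$.

By \eqref{line}, the points $[\exp(\theta\ep^{-2}w)\circ f_\ep]\in\Lambda_\ep$ have tangent directions that converge to $[e]$. Their only possible limit point is therefore $[g]$, so they converge to $[g]$. Thus we can write
$$\exp(\theta\ep^{-2}w)\circ f_\ep=g_\ep\circ h_\ep,$$
where $g_\ep\to g$ uniformly and $h_\ep$ is an automorphism of $\PP^1$ that fixes $0$.

We have $f_\ep(\sigma\ep)=\ep(\alpha+\sigma\beta)+O(\ep^2)$. Lemma \ref{flow} therefore gives
$$g_\ep\big(h_\ep(\sigma\ep)\big)\to\Gamma_{\alpha+\sigma\beta}(\theta)\quad\text{uniformly for }\sigma\in[0,1].$$
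For small $\ep$, the path $\sigma\mapsto h_\ep(\sigma\ep)$ starts at $0$ and is mapped by $g_\ep$ into $\Omega$, while $g_\ep(\partial\Delta)$ does not meet $\Omega$. So the path stays in $\Delta$. Taking $\sigma=1$ and passing to the limit, we obtain $\Gamma(\theta)\in g(\Delta)$.

The point $[g]$ does not depend on $\theta$, so this holds for all small $\theta$. Since $\Gamma'(0)\neq0$, the germs of $\Gamma$ and of $g(\Delta)$ at $x$ coincide.

\smallskip
(c) \emph{We obtain a second line through $[g]$, and a contradiction.}

Let us exchange the roles of $\alpha$ and $\beta$. This changes neither $e$ nor $\Gamma$. Steps (a) and (b) then give a line $\Lambda'\subset\cU_x$ over $\PP\langle\alpha,e\rangle$, and a point $[g']\in\Lambda'$ whose branch at $0$ is again the germ of $\Gamma$. The maps $g$ and $g'$ are thus normalizations of the same irreducible curve, and they mark the same branch. Hence $[g]=[g']$.

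The space $\cU_x$ is smooth. Near $[g]$, we write $\tau=[\kappa]$, where $\kappa$ is a holomorphic map to $T_xX$ with $\kappa([g])=e$. Choose local coordinates on $\cU_x$. Let $\partial_1$ and $\partial_2$ be constant vector fields that are tangent at $[g]$ to $\Lambda$ and $\Lambda'$, respectively. We scale them so that, at $[g]$,
$$\partial_1\kappa\in\beta+\C e,\qquad\partial_2\kappa\in\alpha+\C e .$$
By \eqref{null}, the function $A(\kappa,\kappa)$ vanishes identically. Since $e\in\ker A$, we get at $[g]$
$$0=\tfrac12\,\partial_1\partial_2A(\kappa,\kappa)=A(\partial_1\kappa,\partial_2\kappa)+A(e,\partial_1\partial_2\kappa)=A(\beta,\alpha)=e.$$
This is a contradiction.
\end{proof}

\section{Fano manifolds with fixed points of high order}

Let us return to the varieties $X_m$ from Example \ref{exXm}. We regard $Y$ and $Z$ as the subsets of $X_m$ given by $s=0$ and by $a=0$, respectively.

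For $z\in Z$, the space $S_z$ is the line of pure spinors that defines $z$. For $y\in Y$, the space $S_y$ is the two--dimensional spin module of $y^\perp/y$. The lines in $S_y$ are exactly the $S_z$ with $z\supset y$.
\begin{itemize}
\item We write $\cS\subset Y\times S$ for the rank two bundle with fibers $S_y$.
\item We write $E$ for the bundle over $Y$ with fibers $\Hom(\bigwedge^{m-1}y,S_y)$.
\end{itemize}

\begin{lem}\label{smooth}
The variety $X_m$ is a Fano manifold of Picard number one and dimension $m(m+3)/2$. The subvariety $Z$ has codimension $m$, and $X_m\setminus Z$ is the total space of $E$. Moreover, $E\cong\cS^*$.
\end{lem}
\begin{proof}
The set $X_m$ is the image of a $\PP^1$--bundle over the variety of flags $y\subset z$. So it is closed and irreducible.

The complement of $\PP(S)$ in $\PP(\bigwedge^{m-1}V\oplus S)$ is the total space of the bundle $\Hom(\cO(-1),S)$ over $\PP(\bigwedge^{m-1}V)$. A point $[a+s]$ with $a\neq0$ lies on $X_m$ if and only if $[a]$ represents some $y\in Y$ and $s\in S_y$. Thus $X_m\setminus Z$ is the subbundle $E$ over $Y$.

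Every non--zero element of $\bigwedge^{m-1}z$ is decomposable. So, in the same way, $X_m\setminus Y$ is the rank $m$ bundle over $Z$ with fibers $\Hom(S_z,\bigwedge^{m-1}z)$. These two open sets cover $X_m$. Hence $X_m$ is smooth, of dimension $\dim Z+m=m(m+1)/2+m$, and $Z$ has codimension $m\ge2$. It follows that
$$\Pic X_m=\Pic(X_m\setminus Z)=\Pic Y=\mathbb Z .$$
As $X_m$ is covered by lines, $K_{X_m}$ is not nef. So $-K_{X_m}$ is ample.

Finally, let $y$ be the standard point of $Y$. The weights of $S_y$ are $\frac12(1,\dots,1,\pm1)$, and their sum $(1,\dots,1,0)$ is the weight of $\bigwedge^{m-1}y$. The homogeneous line bundles with fibers $\bigwedge^2S_y$ and $\bigwedge^{m-1}y$ are therefore isomorphic. Hence $E\cong\cS\otimes(\det\cS)^*\cong\cS^*$.
\end{proof}

A linear form $\psi\in S^*$ restricts to a section of $\cS^*\cong E$. The translation of the fibers of $E$ by this section is a vector field on $X_m\setminus Z$. Since $Z$ has codimension at least two, it extends to a holomorphic vector field $v_\psi$ on $X_m$.

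\begin{prop}\label{spinor}
The linear map $S^*\to\fg$, $\psi\mapsto v_\psi$, is injective. For every $x\in X_m\setminus Z$, there is $\psi\ne0$ such that $v_\psi$ vanishes to order at least $\lfloor m/2\rfloor$ at $x$.
\end{prop}
\begin{proof}
The spaces $S_y$ span the irreducible module $S$. This gives the injectivity.

Let $x$ lie over $y\in Y$. In a local trivialization of $E$, the coefficients of $v_\psi$ are the components of the section $\psi$. So the order of $v_\psi$ at $x$ equals the order of this section at $y$.

Write $V=y\oplus V_0\oplus y'$, where $y'$ is isotropic and dual to $y$, and $V_0$ is the orthogonal complement of $y\oplus y'$. Clifford multiplication gives an isomorphism
$$\textstyle\bigwedge y'\otimes S_y\to S .$$
It defines a grading $S=S^0\oplus\dots\oplus S^{m-1}$ with $S^0=S_y$ and $S^{m-1}\ne0$. Multiplication by a vector of $V$ raises the degree by at most one. The algebra $\mathfrak{so}(V)$ acts by quadratic elements of the Clifford algebra, so it raises the degree by at most two.

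Choose $\psi\ne0$ that vanishes on $S^0\oplus\dots\oplus S^{m-2}$. For $\nu\in\mathfrak{so}(V)$, the element $\exp\nu$ maps $S_y$ isomorphically onto $S_{(\exp\nu)y}$. For $s\in S_y$, we have
$$\psi\big((\exp\nu)s\big)=\sum_{j\ge0}\frac1{j!}\,\psi(\nu^js),$$
and the terms with $2j\le m-2$ are zero. Thus this function of $\nu$ vanishes at $0$ to order at least $\lceil(m-1)/2\rceil=\lfloor m/2\rfloor$. The map $\nu\mapsto(\exp\nu)y$ is a submersion at $0$. So the section $\psi$ vanishes at $y$ to at least the same order.
\end{proof}

\begin{cor}\label{numbers}
For $X_m$, we have $\dim G\ge2^m+m(2m+1)+1$. If $m\ge14$, then $\dim G>n^2+2n$.
\end{cor}
\begin{proof}
The algebra $\fg$ contains the fields $v_\psi$, the algebra $\mathfrak{so}(V)$, and the Euler field that scales the fibers of $E$. The sum of these three subspaces is direct. Indeed, $\mathfrak{so}(V)$ acts effectively on $Y$, the other fields are vertical, and the Euler field vanishes on the zero section while no $v_\psi$ with $\psi\ne0$ does.

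For $m=14$, we have $n=119$ and $2^{14}=16384>14399=n^2+2n$. When $m\ge14$ increases by one, $2^m$ doubles, while $n^2+2n$ grows by a factor of at most $(135/119)^2<2$.
\end{proof}

\begin{rem}
We have $m>\sqrt{2n}-\frac32$. So the largest order of a zero at a general point, among the Fano manifolds of Picard number one and dimension at most $n$, is at least $\sqrt{n/2}-O(1)$. It is at most $n$ by Proposition \ref{hwang}. We do not determine its exact growth, nor the least dimension in which (A) or (B) fails.
\end{rem}

\appendix

\section{The minimal rational tangents of $X_m$}\label{ApA}

The translations and the spin group together act transitively on $X_m\setminus Z$. So it is enough to consider a point $x=[a_0]$ of the zero section, where $a_0$ spans $\bigwedge^{m-1}y$ for some $y\in Y$.

There $T_xX_m=T_yY\oplus E_y$, and $T_yY$ contains $y^*\otimes(y^\perp/y)$. We identify $E_y\cong S_y$ with $\C^2$ and $y^\perp/y$ with $\operatorname{Sym}^2\C^2$. We do this so that $z/y=\C q^2$ whenever $z\supset y$ and $S_z=\C q$.

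\begin{prop}\label{vmrt}
The tangent vectors at $x$ of the lines on $X_m$ form the cone
$$\hat\cC_x=\{\phi\otimes q^2+\lambda q:\ \phi\in y^*,\ q\in\C^2,\ \lambda\in\C\}\subset(y^*\otimes\operatorname{Sym}^2\C^2)\oplus\C^2 .$$
Thus $\cC_x$ is a smooth rational normal scroll of dimension $m$, and $\hat\cC_x$ spans a subspace of dimension $3m-1$.
\end{prop}
\begin{proof}
A line through $x$ has the form $t\mapsto[a_0+t(a+s)]$. It lies on $X_m$ if and only if, for small $t\ne0$, the vector $a_0+ta$ represents a point $y_t\in Y$ and $s\in S_{y_t}$.

If $y_t$ is constant, then $s\in S_y$ is arbitrary. These lines give the vectors with $\phi=0$.

Otherwise, the $y_t$ form a pencil of hyperplanes in an $m$--dimensional space $z$. This space is isotropic, because the pencil covers it. The tangent vector of the pencil is $\phi\otimes q^2$, where $S_z=\C q$ and $\ker\phi$ is the intersection of the $y_t$. The condition on $s$ reads $s\in\bigcap_tS_{y_t}=S_z$.

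This gives the stated cone. Its projectivization is the scroll swept out by the subbundle $\cO(-2)^{m-1}\oplus\cO(-1)$ over $\PP^1$. It is smooth and irreducible, and the cone spans the displayed space of dimension $3(m-1)+2$.

A line is determined by its tangent direction, so the lines through $x$ form an irreducible projective family. Since $x$ is a general point, they are the members through $x$ of one minimal family.
\end{proof}

\section{Table}\label{ApB}

The third column gives the order of vanishing from Proposition \ref{spinor}. The fourth column gives the lower bound from Corollary \ref{numbers}, which equals $\dim G$ by \cite[Theorem 1.11]{Pa}.

\begin{center}
\begin{tabular}{|c|c||c|c|c|}
\hline
$m$ & $n$ & $\lfloor m/2\rfloor$ & $\dim G$ & $n^2+2n$\\
\hline\hline
$6$ & $27$ & $3$ & $143$ & $783$\\
$8$ & $44$ & $4$ & $393$ & $2024$\\
$13$ & $104$ & $6$ & $8544$ & $11024$\\
$14$ & $119$ & $7$ & $16791$ & $14399$\\
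$20$ & $230$ & $10$ & $1049397$ & $53360$\\
\hline
\end{tabular}
\end{center}

\end{document}
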